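# Sharp mass concentration and scattering for the $L^2$-critical nonlinear Schrödinger equations of higher orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $L^2$ solutions of $iu_t=(-\Delta)^{\alpha/2}u\mp|u|^{2\alpha/d}u$ for all $\alpha>2$ and $d\ge2$. In the defocusing case every solution is global and scatters. In the focusing case, solutions below the ground state mass scatter, and a solution which blows up at time $T^*$ concentrates the whole ground state mass at the scale $(T^*-t)^{1/\alpha}$. We prove this for radial data (with the radial ground state) for all $\alpha$ and $d$, and for arbitrary data when $\alpha=4$ and $d=2,3,4$. In the remaining cases we obtain a fraction of the ground state mass which is bounded below independently of $d$.

## 1. Introduction

Let $d\ge2$ and $\alpha>2$. We study the Cauchy problem
$$iu_t=Hu-\mu F(u),\qquad u(0)=u_0\in L^2(\mathbb R^d),\tag{1.1}$$
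where $H=(-\Delta)^{\alpha/2}$, $F(u)=|u|^pu$ and $p=2\alpha/d$. It is focusing for $\mu=1$ and defocusing for $\mu=-1$. Complex conjugation turns it into the equation of [6]. Put $\sigma=p+2$. With the unitary Fourier transform, the mass, momentum and energy are
$$M(u)=\|u\|_2^2,\qquad \mathcal P(u)=\int\xi|\hat u|^2d\xi,\qquad E(u)=\|u\|_{\dot H^{\alpha/2}}^2-\frac{2\mu}\sigma\|u\|_\sigma^\sigma .$$

Fourth order dispersion arises in nonlinear optics [14], and the $L^2$-critical case was analysed in [12]. For $\alpha=2$, concentration of $L^2$ blow-up solutions was proved by Bourgain [5] and Bégout and Vargas [2]. The concentrated mass was related to the scattering threshold in [16, 17], and Dodson [10, 11] determined that threshold. For $\alpha>2$, Chae, Hong and Lee [6] proved that blow-up at $T^*<\infty$ forces
$$\limsup_{t\nearrow T^*}\ \sup_x\int_{B(x,(T^*-t)^{1/\alpha})}|u(t)|^2\ge\epsilon,\tag{1.2}$$
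with a small $\epsilon>0$ depending on $M(u)$.

The natural amount of mass is the best constant $M_Q$ in
$$\frac2\sigma\|f\|_\sigma^\sigma\le\Big(\frac{M(f)}{M_Q}\Big)^{\alpha/d}\|f\|^2_{\dot H^{\alpha/2}}.\tag{1.3}$$
Let $M_Q^{\rm rad}\ge M_Q$ be the best constant for radial $f$. Both are attained, by [3] and by the compact radial Sobolev embedding. A suitably scaled optimizer solves $HQ+Q=F(Q)$ and has mass $M_Q$, respectively $M_Q^{\rm rad}$.

For $\alpha=4$, concentration of $M_Q$ has been obtained under additional Sobolev regularity; see [9] and its references. The work closest to ours is that of Pausader and Shao [18], for $\alpha=4$ and $d\ge5$. They proved scattering in the defocusing case, for radial focusing data with $M<M_Q$, and for general focusing data with $M<4^{-d/8}M_Q$.

Write $S_I(u)=\int_I\|u(t)\|_\sigma^\sigma dt$. Solutions belong to $C_tL^2_x$ and have finite $S_I$ on compact intervals. Blow-up at $T^*<\infty$ means $S_{[0,T^*)}(u)=\infty$. By the Strichartz estimates, this follows from the mixed norm blow-up assumed in [6]. If $S$ is finite on the maximal lifespan, then $u$ is global and *scatters*: $e^{itH}u(t)$ converges in $L^2$ as $t\to\pm\infty$.

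Let $\varrho=\varrho(d,\alpha)$ be the largest applicable number in the following list:

- (a) $1$, if $\alpha=4$ and $d=2,3,4$;
- (b) $\frac23(\frac9{10})^{d/2}$, if $\alpha=4$;
- (c) $2^{-(\alpha-2)d/\alpha}$;
- (d) $\Big(\frac{(\alpha-2)d-\alpha}{(\alpha-2)(d+2\alpha)}\Big)^{2+d/\alpha}$, if $(\alpha-2)d>\alpha$.

The number in (d) tends to $e^{-(2\alpha-3)/(\alpha-2)}$ as $d\to\infty$, so $\inf_d\varrho>0$ for each $\alpha$. The number in (b) exceeds $4^{-d/8}$ for every $d\ge5$.

**Theorem 1.1.** *Suppose that a solution of (1.1) blows up at $T^*<\infty$. Then $\mu=1$, and for each $\eta>0$ there is $A=A(d,\alpha,M(u),\eta)$ such that*
$$\limsup_{t\nearrow T^*}\ \sup_x\int_{B(x,A(T^*-t)^{1/\alpha})}|u(t)|^2\ge\varrho M_Q-\eta .$$
*If $u$ is radial, this holds with $x=0$ and with $M_Q^{\rm rad}$ in place of $\varrho M_Q$.*

Covering the ball by smaller ones gives (1.2). For $\alpha=4$, the preprint [8] shows that radial $H^2$ data of negative energy blow up in finite time, which makes $M_Q^{\rm rad}$ optimal. For $\alpha=4$ and $d=2,4$ one also has $M_Q^{\rm rad}=M_Q$ [4]. We do not use these two facts.

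Let $M_c$ be the supremum of those $m$ for which $S$ is uniformly bounded over all solutions of mass at most $m$. Define $M_c^{\rm rad}$ in the same way for radial solutions. Below these masses all solutions are global and scatter.

**Theorem 1.2.** *If $\mu=-1$, then $M_c=\infty$. If $\mu=1$, then $M_c^{\rm rad}=M_Q^{\rm rad}$ and $\varrho M_Q\le M_c\le M_Q$. In particular $M_c=M_Q$ for $\alpha=4$ and $d=2,3,4$.*

We have not been able to decide whether $M_c=M_Q$ for the other pairs $(d,\alpha)$.

The restriction $d\ge5$ in [18] comes from a double Duhamel argument, which gives regularity to a minimal counterexample. We obtain a counterexample of finite energy from a time averaged local smoothing estimate instead. For this we adapt two ideas of Dodson, the long-time Strichartz estimate [10] and the flattening of the scale function [11]. The last step is a virial argument, corrected by the momentum or taken transversally to it, as in [18]. Its coercivity up to $M_Q$ in case (a) is a new refinement of (1.3), in the spirit of Banica's inequality [1].

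Section 2 contains the estimates and Section 3 proves the theorems. Two compactness lemmas are proved in the Appendix.

## 2. Preliminary

Let $P_N,P_{\le N},P_{>N}$ be the usual smooth radial Littlewood–Paley operators for dyadic $N$. We write $u_N=P_Nu$ and $D=-i\nabla$. Implicit constants may depend on $d$, $\alpha$ and the mass.

For $2<q\le\infty$ and $2\le r<\infty$ with $\frac2q+\frac dr\le\frac d2$, put $\beta(q,r)=\frac d2-\frac dr-\frac\alpha q$. The following lemma is a standard consequence of stationary phase, [15], Bernstein's inequality and scaling; compare [6, Lemma 2.1].

**Lemma 2.1.** *If $iw_t=Hw+G$ on an interval containing $t_0$, then for any two such pairs*
$$N^{-\beta(q,r)}\|w_N\|_{L^q_tL^r_x}\lesssim\|w_N(t_0)\|_2+N^{\beta(\tilde q,\tilde r)}\|G_N\|_{L^{\tilde q'}_tL^{\tilde r'}_x}.$$

Since $\beta(\sigma,\sigma)=0$, contraction in $L^\sigma_{t,x}$ gives the usual local theory. This includes conservation of mass, solutions with prescribed scattering data, and $S_{\mathbb R}(u)\lesssim M(u)^{\sigma/2}$ for small mass.

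It also gives *stability*. Suppose that $\tilde u$ solves (1.1) on $I\ni0$ up to an error $G$, and $S_I(\tilde u)\le C$. Put $w=e^{-itH}(u_0-\tilde u(0))$. If $\epsilon=\|w\|_{L^\sigma_{t,x}}+\|G\|_{L^{\sigma'}_{t,x}}$ is small in terms of $C$, then $u$ exists on $I$ and
$$\|u-\tilde u-w\|_{L^\sigma_{t,x}\cap L^\infty_tL^2_x}\lesssim_C\epsilon .$$

Call $u$ *subthreshold* if $\mu=-1$, or $M(u)<M_Q$, or $u$ is radial and $M(u)<M_Q^{\rm rad}$.

**Lemma 2.2.** *A subthreshold solution with $u(t_0)\in H^{\alpha/2}$ is global, and $\|u(t)\|_{\dot H^{\alpha/2}}\sim\|u(t_0)\|_{\dot H^{\alpha/2}}$. Moreover $\nabla u\in L^\sigma_{t,x}$ locally in time, and $\mathcal P(u)$ is conserved.*

*Proof.* Replace $F(u)$ by $P_{\le N}F(P_{\le N}u)$. The new equation conserves the mass and $\|u\|_{\dot H^{\alpha/2}}^2-\frac{2\mu}\sigma\|P_{\le N}u\|_\sigma^\sigma$. By (1.3), the latter is comparable to $\|u\|^2_{\dot H^{\alpha/2}}$. The stability argument is uniform in $N$, so the new solutions converge to $u$ in $C_tL^2_x$ on compact intervals. This gives the upper bound, and hence global existence. Exchanging $t$ and $t_0$ gives the lower bound.

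Stability applied to translates of $u$ bounds the difference quotients in $L^\sigma_{t,x}$. Since $F(u)\in L^{\sigma'}_{t,x}$, this justifies the usual computation of $\frac d{dt}\mathcal P=0$. ∎

### 2.1. High frequencies

Fix $q\in(2,\sigma)$ sufficiently close to $2$, depending only on $d$ and $\alpha$. Let $\frac2q+\frac dr=\frac d2$ and $\delta=(\alpha-2)/q$. On a time interval $J$ put
$$b_N=\max\big(\|u_N\|_{L^\infty_tL^2_x},\,N^\delta\|u_N\|_{L^q_tL^r_x}\big),\qquad B_N=\Big(\sum_{L>N}b_L^2\Big)^{1/2}.$$
Interpolation, Bernstein's inequality and the Littlewood–Paley theorem give $\|u_N\|_{L^\sigma_{t,x}}\lesssim b_N$ and $\|u_{>N}\|_{L^\sigma_{t,x}}\lesssim B_N$.

For $0<e<d/2$ let $\|\cdot\|_{[e]}$ denote the norm of $L^{2d/(d-2e)}$, so that $\|\cdot\|_r=\|\cdot\|_{[2/q]}$. Hölder's inequality becomes
$$\int\prod_j|f_j|^{a_j}\le\prod_j\|f_j\|_{[e_j]}^{a_j}\qquad\text{if }\sum a_j=\sigma,\quad\sum a_je_j=\alpha .$$

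Given $N$ and $\Gamma>1$, set
$$c_L(t)=L^{-2/q}\|u_L(t)\|_r\lesssim1,\qquad\Lambda_\Gamma(t)=\sup_{L\le N}Lc_L(t)^{1/\Gamma}\lesssim N.$$
Note that $\|c_L\|_{L^q_t}\le L^{-\alpha/q}b_L$. Interpolation with $L^2$ when $e<2/q$, and Bernstein's inequality otherwise, give
$$\|u_L\|_{[e]}\lesssim L^e\min(1,\Lambda_\Gamma/L)^{\Gamma\min(1,qe/2)},\qquad L\le N.\tag{2.1}$$
Summing, we find that if $0<e_1\le e_2$, $2/q\le e_2<d/2$ and $0\le\rho<\Gamma-e_2$, then
$$\|u_{\le N}\|_{[e_1]}\lesssim\Lambda_\Gamma^{e_1},\qquad\sum_{L\le N}L^\rho\|u_L\|_{[e_2]}\lesssim\Lambda_\Gamma^{\rho+e_2}.\tag{2.2}$$
With $v=u_{\le N}$, we shall use the splitting
$$F(u)=F(v)+G_1+G_2,\qquad|G_1|\lesssim|v|^p|u_{>N}|,\quad|G_2|\lesssim|u_{>N}|^{p+1}.\tag{2.3}$$

**Lemma 2.3.** *There is $s>\alpha/2$ with the following property. Put $W_N=\sum_{L\le N}(L/N)^sb_L$. Every solution on $J\ni t_0$ satisfies, uniformly in $J$,*
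$$B_N\lesssim\Big(\sum_{L>N}\|u_L(t_0)\|_2^2\Big)^{1/2}+B_N^{p+1}+W_N^{q-2}B_N+W_N^{q-1}.$$

*Proof.* Let $e_2=\max\big(\frac2q,\frac{\alpha-2/q}{p+1}\big)<\frac d2$. Its limit $e_2^0$ as $q\to2$ is less than $\alpha-1$. Before choosing $q$, fix $0<\kappa<\min(1,p)$ with $(1+\kappa)e_2^0<\alpha-1$. Define
$$\Gamma=\frac{\alpha+1+\kappa-2/q}{q-1},\qquad s=\Gamma-\frac\alpha q=\frac{1+\kappa+\delta}{q-1}.$$
For $q$ near $2$ we have $s>\alpha/2$ and $1+\kappa+e_2<\Gamma$. With $\Lambda=\Lambda_\Gamma$ we also have $\|\Lambda^\Gamma\|_{L^q_t}\le N^sW_N$. We apply Lemma 2.1 to the three terms in (2.3).

By the Littlewood–Paley theorem, $G_2$ contributes at most a multiple of $\|G_2\|_{L^{\sigma'}_{t,x}}\lesssim B_N^{p+1}$.

For $G_1$ take $e=(\alpha-4/q)/p$, which stays away from zero as $q\to2$. By (2.1), $\|v\|_{[e]}^p\lesssim N^{pe}(\Lambda/N)^{(q-2)\Gamma}$. The $L_t^{q/(q-2)}$ norm of this quantity is $O(N^{2\delta}W_N^{q-2})$. Since $\|u_{>N}\|_{L^q_tL^r_x}\lesssim N^{-\delta}B_N$, we get
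$$\|G_1\|_{L^{q'}_tL^{r'}_x}\lesssim N^\delta W_N^{q-2}B_N.$$
This is acceptable because $\sum_{L>N}L^{-\delta}\lesssim N^{-\delta}$.

For $F(v)$ write $v_\pm=v(\cdot\pm y)$. Taylor's formula gives
$$|F(v_+)+F(v_-)-2F(v)|\lesssim|v|^p|v_++v_--2v|+\sum_\pm(|v|+|v_\pm|)^{p-\kappa}|v_\pm-v|^{1+\kappa}.$$
For $\kappa'\in\{0,\kappa\}$ define $e_1$ by $(p-\kappa')e_1+(1+\kappa')e_2+2/q=\alpha$. Then $0<e_1\le e_2$. Measure the differences in $[e_2]$ and the other factors in $[e_1]$. By (2.2), the $L^{r'}$ norm of the left side is $O(|y|^{1+\kappa}\Lambda^{(q-1)\Gamma})$. The kernel of $P_L$ is even and has mean zero, so
$$\|P_LF(v)\|_{L^{q'}_tL^{r'}_x}\lesssim L^{-1-\kappa}(N^sW_N)^{q-1}=N^\delta(N/L)^{1+\kappa}W_N^{q-1}.$$
Multiply by $L^{-\delta}$ and sum over $L>N$. ∎

### 2.2. A positive commutator

Let $\varphi$ be a smooth radial cutoff, supported in the unit ball and equal to $1$ near $0$. For $0<\epsilon\le1$ write $|\xi|^\alpha=h_\epsilon+k_\epsilon$, where $k_\epsilon=|\xi|^\alpha\varphi(\xi/\epsilon)$. The kernel of $k_1(D)$ and its gradient are $O(\langle x\rangle^{-d-\alpha})$. Hence
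$$\|[k_\epsilon(D),\psi]\|_{L^2\to H^1}\lesssim\epsilon^{\alpha-1}\|\nabla\psi\|_\infty.\tag{2.4}$$

Let $\psi_0(y)=y/\langle y\rangle$ and $\mathcal A=\frac12(\psi_0\cdot D+D\cdot\psi_0)$. Let $X_j$ run over the operators $\langle y\rangle^{-3/2}D_k$ and $\langle y\rangle^{-3/2}(y_kD_l-y_lD_k)$, $k<l$. The Jacobian matrix of $\psi_0$ satisfies
$$\psi_0'(y)\xi\cdot\xi=\sum_jX_j(y,\xi)^2.\tag{2.5}$$
Put $\mathcal E(f)=\sum_j\|X_jf\|^2_{H^{\alpha/2-1}}$.

**Lemma 2.4.** *For $f\in H^\infty$ we have $\langle i[H,\mathcal A]f,f\rangle\ge c\,\mathcal E(f)-C\|f\|_2^2$.*

*Proof.* By (2.4) we may replace $H$ by $h_1(D)$. We use the Weyl calculus [13, §§18.5–18.6] for the classes $S^{m,l}$ defined by
$$|\partial_y^\beta\partial_\xi^\gamma a|\lesssim\langle\xi\rangle^{m-|\gamma|}\langle y\rangle^{l-|\beta|}.$$
Each term of the composition formula gains $\langle\xi\rangle^{-1}\langle y\rangle^{-1}$. The even terms cancel in a commutator, and the first order term vanishes in a square.

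Let $m(\xi)>0$ be smooth and equal to $|\xi|^{\alpha/2-1}$ for $|\xi|\ge1$. Put $a_j=mX_j\in S^{\alpha/2,-1/2}$. By (2.5),
$$i[h_1(D),\mathcal A]-\alpha\sum_j(a_j^w)^2\in\mathrm{Op}(S^{\alpha-2,-3}+S^{0,0}).$$
Also $a_j^w-m(D)X_j\in\mathrm{Op}(S^{\alpha/2-1,-3/2})$. Thus, with $\tilde f=\langle y\rangle^{-3/2}f$, the quadratic form is at least
$$c\,\mathcal E(f)-C\|\tilde f\|^2_{H^{\alpha/2-1}}-C\|f\|_2^2.$$
Since $\|\tilde f\|^2_{H^{\alpha/2}}\lesssim\mathcal E(f)+\|\tilde f\|^2_{H^{\alpha/2-1}}$, the middle term is absorbed by interpolation between $L^2$ and $H^{\alpha/2}$. ∎

### 2.3. Refinement of the Gagliardo–Nirenberg inequality

Write $\xi=(\xi_1,\xi')$. For $0\ne f\in H^{\alpha/2}$ let $a=\mathcal P(f)/M(f)$ and
$$\mathcal G(f)=\int|\xi|^{\alpha-2}\xi\cdot(\xi-a)|\hat f|^2,\qquad\mathcal G_\perp(f)=\int|\xi|^{\alpha-2}|\xi'|^2|\hat f|^2 .$$

**Proposition 2.5.** *If $\varrho$ is the number in (a), (b) or (c), then*
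$$\frac2\sigma\|f\|_\sigma^\sigma\le\Big(\frac{M(f)}{\varrho M_Q}\Big)^{\alpha/d}\mathcal G(f).$$
*For the number in (d), the same holds with $\mathcal G_\perp$ in place of $\mathcal G$.*

*Proof.* Put $\Phi(f)=\frac2\sigma M_Q^{\alpha/d}\|f\|_\sigma^\sigma$, which is invariant under modulation. A linear change of variables in (1.3) gives
$$\Phi(f)\le(\lambda_1\lambda_2^{d-1})^{-\frac\alpha{2d}}M(f)^{\frac\alpha d}\int(\lambda_1\xi_1^2+\lambda_2|\xi'|^2)^{\alpha/2}|\hat f|^2 .\tag{2.6}$$
Assume $M(f)=1$. Write $\mathbb E$ for integration against $|\hat f|^2d\xi$, and put $Y=\xi-a$, so that $\mathbb EY=0$.

*Case (c).* We have
$$\mathcal G=\mathbb E\,(|\xi|^{\alpha-2}\xi-|a|^{\alpha-2}a)\cdot Y\ge2^{2-\alpha}\,\mathbb E|Y|^\alpha\ge2^{2-\alpha}\Phi.$$

*Case (d).* Put $\nu=\frac\alpha2-1$, $\phi=|\xi|^{\alpha-2}|\xi'|^2$ and $\phi_\lambda=(\lambda\xi_1^2+|\xi'|^2)^{\alpha/2}$. Direct integration gives $\int_0^1\phi_\lambda^{-1}\,d(\lambda^\nu)=\phi^{-1}$. So the functions defined by $\hat f_\lambda=(\phi/\phi_\lambda)\hat f$ satisfy
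$$f=\int_0^1f_\lambda\,d(\lambda^\nu),\qquad\int_0^1\!\!\int\phi_\lambda|\hat f_\lambda|^2d\xi\,d(\lambda^\nu)=\mathcal G_\perp(f),\qquad M(f_\lambda)\le\lambda^{-2\nu}.$$
Minkowski's inequality, (2.6) and Hölder's inequality give
$$\Phi(f)\le\Big(\int_0^1\lambda^{-\frac{\alpha(\alpha-3/2)}{d+2\alpha}}d(\lambda^\nu)\Big)^{\sigma-1}\mathcal G_\perp(f)=\varrho^{-\alpha/d}\mathcal G_\perp(f).$$

*Case (b).* Now $\alpha=4$. Rotate so that $a=b\mathbf e_1$. Then
$$\mathcal G=\mathbb E\big[|Y|^4+3bY_1|Y|^2+b^2(|Y|^2+2Y_1^2)\big].\tag{2.7}$$
Put $t=Y_1^2/|Y|^2$ and minimize over $b$. The integrand is at least
$$\frac{4-t}{4+8t}|Y|^4\ge\Big(\frac9{10}-\frac t2\Big)^2|Y|^4.$$
The last inequality says that $0.76-3.88t+6.2t^2-2t^3\ge0$. This cubic is at least $0.76-3.88t+5.2t^2>0$ on $[0,\frac12]$, and it increases on $[\frac12,1]$. Apply (2.6) to $e^{-ia\cdot x}f$ with $\lambda_1=\frac25$ and $\lambda_2=\frac9{10}$.

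*Case (a).* Scale so that $\mathbb E|Y|^2=1$, and set
$$\tau=\mathbb EY_1^2\in(0,1),\qquad c=-\frac{\mathbb E\,Y_1|Y|^2}{1+2\tau},\qquad\omega=c^2,\qquad Z=Y+c\,\mathbf e_1 .$$
Put $K=\mathbb E|Z|^4$ and $V=\operatorname{Var}|Z|^2=K-(1+\omega)^2>0$. Expanding gives
$$K=\mathbb E|Y|^4-2(1+2\tau)\omega+\omega^2,\qquad\operatorname{Cov}(Z_1,|Z|^2)=-c .$$
In particular $V\ge\omega/\tau\ge(4-4\tau)\omega$. Minimizing the expectation (2.7) over $b$, we obtain
$$\mathcal G\ge G_0:=K-\frac{1+2\tau}4\omega-\omega^2=1+V+\Big(\frac74-\frac\tau2\Big)\omega\ge1+\Big(\frac{23}4-\frac92\tau\Big)\omega.\tag{2.8}$$
We prove $\Phi\le G_0$ separately for $\omega\le\omega_d$ and $\omega\ge\omega_d$, where
$$\omega_2=2.5-1.25\tau,\qquad\omega_3=0.98-0.79\tau,\qquad\omega_4=0.83-0.75\tau .$$

*Small $\omega$.* Modulate $f$ so that its frequency is distributed as $Z$. Choose its phase so that $\int f^2$ is real. Then $f=f_1+if_2$ with $f_1,f_2$ real and orthogonal. Put
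$$M_j=\|f_j\|_2^2,\qquad K_j=\|\Delta f_j\|_2^2,\qquad\mathcal D=M_1K_2+M_2K_1.$$
Thus $M_1+M_2=1$ and $K_1+K_2=K$.

We use the classical complexification device of Marcinkiewicz and Zygmund. Apply (1.3) to $f_1\cos\theta+f_2\sin\theta$ and integrate over $\theta\in[0,2\pi]$. The cross term is odd in $\theta$, so
$$\Phi\int|\cos\theta|^{p+2}\le\int(M_1\cos^2\theta+M_2\sin^2\theta)^{p/2}(K_1\cos^2\theta+K_2\sin^2\theta).$$
Since $p=8/d\ge2$, the first factor is at most $M_1|\cos\theta|^p+M_2|\sin\theta|^p$. For $d=2$ it is smaller than this by exactly $M_1M_2\cos^22\theta$. Integration gives
$$\Phi\le K-\frac p{p+1}\mathcal D-\mathbf 1_{d=2}\cdot\frac45M_1M_2K.\tag{2.9}$$

To bound $\mathcal D$ from below, let $T$ be the multiplier $1-(|\xi|^2-1-\omega)/V$, and put $\gamma=1+1/V$. Then
$$\|Tf_1\|_2^2+\|Tf_2\|_2^2=\gamma,\qquad c\gamma=\langle D_1Tf,f\rangle=2\int Tf_1\,\partial_1f_2=-2\int Tf_2\,\partial_1f_1 .$$
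Let $n_j=\sqrt{M_jK_j}\ge\|\nabla f_j\|_2^2$. By Cauchy–Schwarz, $\omega\gamma^2\le4\|Tf_1\|_2^2n_2$ and $\omega\gamma^2\le4\|Tf_2\|_2^2n_1$. Hence $\omega\gamma(n_1+n_2)\le4n_1n_2$.

Now $\mathcal D\ge2n_1n_2$ and $K=n_1^2+n_2^2+\mathcal D$. Since $y/\sqrt{n_1^2+n_2^2+y}$ increases in $y$,
$$\frac{\mathcal D}{\sqrt K}\ge\frac{2n_1n_2}{n_1+n_2}\ge\frac{\omega\gamma}2 .$$
Also $K\gamma^2\ge((1+\omega)^2+V)(1+2/V)\ge(1+\omega+\sqrt2)^2$. Therefore $\mathcal D\ge\frac\omega2(1+\sqrt2+\omega)$.

In the same way, $c=2\int f_1\partial_1f_2=-2\int f_2\partial_1f_1$ gives $\omega\le4M_1M_2(1+\omega)$. Moreover $K\ge(1+\omega)^2+\omega$. So (2.9) implies $\Phi\le G_0$ whenever
$$\frac{p(1+\sqrt2+\omega)}{2(p+1)}+\frac{\mathbf 1_{d=2}}5\Big(1+\omega+\frac\omega{1+\omega}\Big)\ge\frac14+\frac\tau2+\omega .$$
For $d=3,4$ this is a linear inequality, and it holds for $\omega\le\omega_d$. For $d=2$ it holds for $\omega\le1$ even without the term $\frac\omega{1+\omega}$. For $1\le\omega\le\omega_2$ it holds because that term is at least $\frac12$.

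*Large $\omega$.* Del Pino and Dolbeault [7] proved that $(1+|x|^2)^{-1/(m-1)}$ optimizes the scale invariant inequality
$$\|f\|_{2m}\le C\|\nabla f\|_2^\vartheta\|f\|_{m+1}^{1-\vartheta}$$
when $m>1$ and $m(d-2)\le d$. Take $m=\sigma/2$ and evaluate on the optimizer. For $d=2,3,4$ respectively, this gives
$$\int|f|^6\le\frac{\|\nabla f\|_2^2}\pi\int|f|^4,\qquad\int|f|^{\frac{14}3}\le0.061\|\nabla f\|_2^3\Big(\int|f|^{\frac{10}3}\Big)^{\frac12},\qquad\int|f|^4\le\frac{3\|\nabla f\|_2^4}{32\pi^2}.$$
The exact middle constant is $\frac{8\pi}{15}(\frac{9\pi}5)^{-3/2}(\frac{4\pi}3)^{-1/2}$. Since $M(f)=1$, we have $\int|f|^{m+1}\le(\int|f|^\sigma)^{1/2}$. Testing (1.3) on a Gaussian gives
$$\frac2\sigma M_Q^{4/d}\le\frac{\pi^2}4d(d+2)(\sigma/2)^{d/2}.$$
Together these yield $\Phi\le C_d\|\nabla f\|_2^4$, with $C_2=6$, $C_3=3.2$ and $C_4=\frac94$. After a modulation and a linear change of variables,
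$$\Phi\le C_d\big(\lambda_1\tau+\lambda_2(1-\tau)\big)^2\qquad\text{whenever }\lambda_1\lambda_2^{d-1}\ge1 .$$
We optimize for $d=2$. We take $(\lambda_1,\lambda_2)=(\frac9{16},\frac43)$ for $d=3$, and $(\frac35,\frac65)$ for $d=4$. Comparing with (2.8) for $\omega\ge\omega_d$ gives the following bounds.

| $d$ | upper bound for $\Phi$ | lower bound for $G_0-\Phi$ |
|---|---|---|
| 2 | $24\tau(1-\tau)$ | $15.37-42.44\tau+29.62\tau^2$ |
| 3 | $3.2(\frac43-\frac{37}{48}\tau)^2$ | $0.94-2.38\tau+1.65\tau^2$ |
| 4 | $\frac94(\frac65-\frac35\tau)^2$ | $2.53-4.81\tau+2.56\tau^2$ |

All three quadratics have negative discriminant, so $\Phi\le G_0$. ∎

## 3. Proof of Theorems

Write $g_{N,x_0}f(x)=N^{d/2}f(N(x-x_0))$. We need two consequences of concentration compactness, which are proved in the Appendix. Both also hold in the radial class, with $M_c^{\rm rad}$ in place of $M_c$ and all centres at the origin.

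**Lemma 3.1.** *Suppose $M_c<\infty$. There is a nonempty compact set $\mathcal C\subset L^2$ of functions of mass $M_c$ with the following property. For every solution with $u(0)\in\mathcal C$ there are times $0=t_0<t_1<\cdots$ and parameters $N_k,x_k$ such that $u(t_k)\in g_{N_k,x_k}\mathcal C$, and the blocks $I_k=[t_k,t_{k+1}]$ satisfy*
$$S_{I_k}(u)=1,\quad|I_k|\sim N_k^{-\alpha},\quad N_{k+1}\sim N_k,\quad|x_{k+1}-x_k|\lesssim N_k^{-1}.$$
*The functions $g_{N_k,x_k}^{-1}u(t)$, $t\in I_k$, lie in a fixed compact set, and*
$$b_L(I_k)\lesssim1,\qquad\lim_{A\to\infty}\ \sup_k\sup_{L\ge AN_k}\big(b_L(I_k)+B_L(I_k)\big)=0.\tag{3.1}$$
*At least one such solution has $N_k\le1$ for all $k\ge0$.*

**Lemma 3.2.** *Suppose $M_c<\infty$. For $m,\eta>0$ there is $A$ such that every solution of mass at most $m$ which blows up at $T^*<\infty$ satisfies*
$$\limsup_{t\nearrow T^*}\ \sup_x\int_{B(x,A(T^*-t)^{1/\alpha})}|u(t)|^2\ge M_c-\eta .$$

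*Proof of Theorem 1.2.* The solutions $e^{it}Q$ give the upper bounds. Suppose that one of the lower bounds fails. The solutions in Lemma 3.1 are then subthreshold. Take one with $N_k\le1$; it is global forward in time. There are four steps:

- a long-time Strichartz estimate;
- exclusion of a rapid decay of $N_k$;
- passage to a solution of finite energy;
- the virial argument.

Constants may depend on $\mathcal C$. Put $N(t)=N_k$ on $I_k$, and let $x(t)$ be piecewise linear with $x(t_k)=x_k$. Then $|\dot x|\lesssim N(t)^{\alpha-1}$.

**Step 1.** For an interval $J$ made of blocks, put $\Theta(J)=(\sum_{I_k\subset J}N_k^{3/2})^{2/3}$. Let $N_J$ be the least dyadic number with $N_J\ge A\Theta(J)$. We claim that for each small $\epsilon$ one can choose $A$ so that, for all bounded $J$ and $N=N_J$,
$$B_N(J)\le\epsilon,\qquad b_L(J)^q\le C\epsilon^q(N/L)^{3/2}\quad(L\le N),\tag{3.2}$$
with $C$ independent of $\epsilon$.

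By (3.1), choose $A_0$ so that $b_L(I_k)+B_L(I_k)\le\epsilon^2$ for $L\ge A_0N_k$. Then choose $A$ with $(A_0/A)^{3/2}\le\epsilon^q$. We argue by induction on the number of blocks. Splitting $J$ in two, or using the choice of $A_0$ if $J$ is one block, gives $B_N(J)\le2\epsilon$.

Given $L\le N$, cut $J$ greedily into $O((N/L)^{3/2})$ pieces $J'$, each of which is a single block or satisfies $A\Theta(J')\le L/2$. Pieces of the second kind are proper subintervals of $J$, so on them $b_L\le B_{L/2}\le\epsilon$ by induction. On a single block $b_L\le\epsilon^2$ unless $A_0N_k>L$. There are at most $\epsilon^q(N/L)^{3/2}$ such exceptions, and on each of them $b_L\lesssim1$.

Summing $q$-th powers proves the second bound in (3.2). Hence $W_N\lesssim\epsilon$. Lemma 2.3 now gives $B_N\lesssim\epsilon^2+\epsilon^{p+1}+\epsilon^{q-1}$, which closes the induction for small $\epsilon$.

**Step 2.** We show that
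$$\sum_kN_k^{3/2}=\infty.\tag{3.3}$$
Otherwise (3.2) extends to $J=[t_j,\infty)$ by monotone convergence. So $B_N+W_N\lesssim\epsilon$ for all $N\ge N_J$. Apply Lemma 2.3 with initial time $t_k$ and let $k\to\infty$. Since $N_k\to0$, the first term disappears by (3.1). Absorbing the terms containing $B_N$, we get $b_{2N}\le B_N\le C\epsilon^{q-2}W_N$. Therefore
$$W_{2N}=2^{-s}W_N+b_{2N}\le(2^{-s}+C\epsilon^{q-2})W_N .$$
Fix $\epsilon$ so small that the factor on the right is less than $2^{-\alpha/2}$. Then $\|u(t_j)\|_{\dot H^{\alpha/2}}\lesssim N_J^{\alpha/2}$, which tends to zero as $j\to\infty$. By Lemma 2.2, $u=0$, a contradiction.

**Step 3.** We construct a solution with data in $\mathcal C$ whose block times satisfy
$$\int_0^{t_j}\|u(t)\|^2_{\dot H^{\alpha/2}}\,dt\lesssim j\qquad(j\ge1).\tag{3.4}$$
Let $J=[0,t_n]$, $N=N_J$ and $v=u_{\le N}$. By (3.3), $N\to\infty$ as $n\to\infty$. Since $N_k\le1$, we also have $N\lesssim(\sum_{k<n}N_k)^{2/3}$.

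*The truncation error.* The function $v$ solves $iv_t=Hv-\mu F(v)-\mu G$, where
$$G=P_{\le N}(G_1+G_2)-P_{>N}F(v).$$
With $w=|\nabla v|+N(t)|v|$, we claim that
$$\int_J\!\int|G|\,w\,dx\,dt\lesssim N.\tag{3.5}$$
First, (3.2) gives $\|w\|_{L^\sigma_{t,x}}\lesssim\sum_{L\le N}Lb_L+(\sum_{k<n}N_k^\sigma)^{1/\sigma}\lesssim N$. This handles $G_2$.

For the other terms take $\Gamma=(\alpha+2)/q$ and $e_2=\max(2/q,\alpha/\sigma)$, and define $e_1$ by $pe_1+2e_2=\alpha$. For $q$ near $2$ we have $0<e_1\le e_2<\alpha/q$ and $1+e_2<\Gamma$. Put $\Lambda=\Lambda_\Gamma+N(t)\lesssim N$. By (2.2) and (3.2),
$$\|v\|_{[e_1]}\lesssim\Lambda^{e_1},\qquad\|w\|_{[e_2]}\lesssim\Lambda^{1+e_2},\qquad\int_J\Lambda^{\alpha+2}\lesssim\sum_{L\le N}L^2b_L^q+\sum_{k<n}N_k^2\lesssim N^2 .$$
By Bernstein's inequality and $|\nabla F(v)|\lesssim|v|^p|\nabla v|$, the term $P_{>N}F(v)$ contributes $O(N^{-1}\int_J\Lambda^{\alpha+2})=O(N)$.

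Finally $q'(\alpha+1-e_2)\ge\alpha+2$. So $G_1$ contributes at most a multiple of
$$\big\|\|u_{>N}\|_{[e_2]}\big\|_{L^q_t}\,\|\Lambda^{\alpha+1-e_2}\|_{L^{q'}_t}\lesssim N^{e_2-\alpha/q}\,N^{\alpha+1-e_2-\alpha/q'}=N.$$
This proves (3.5).

*Flattening the scale.* Fix a large even integer $m$, and let $n\ge m$. Constants below do not depend on $m$ or $n$. For $0\le k<n$ define
$$\nu_k=\max_{U\ni k}\ \min_{i\in U}N_i,$$
where $U$ runs over the sets of $m$ consecutive integers in $[0,n)$. Put $\nu_n=\nu_{n-1}$. For $k<n$ we have $C^{-m}N_k\le\nu_k\le N_k$.

If $\nu_{k+1}<\nu_k$, an optimal $U$ for $k$ ends at $k$. Shifting it by one shows that $\nu_{k+1}=N_{k+1}$. The case $\nu_{k+1}>\nu_k$ is symmetric. Thus $\nu_k\sim\nu_{k+1}\sim N_k$ whenever $\nu_k\ne\nu_{k+1}$.

Every component of a set $\{k<n:\nu_k\ge\lambda\}$ has at least $m$ elements. Integrating in $\lambda$ gives
$$\sum_{k<n}|\nu_{k+1}-\nu_k|\le\frac2m\sum_{k<n}\nu_k.\tag{3.6}$$
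Let $\ell(t)$ be piecewise linear with $\ell(t_k)=\sqrt m/\nu_k$. Since $\alpha'=\frac{\alpha}{\alpha-1}\in(1,2)$,
$$\int_{I_k}|\dot\ell|^{\alpha'}\lesssim m\frac{|\nu_{k+1}-\nu_k|}{\nu_k},\qquad\int_{I_k}\big(\ell^{-\alpha}+|\dot x|^{\alpha'}+\|v\|_\sigma^\sigma\big)\lesssim1.\tag{3.7}$$

*Local smoothing.* Put $y=(x-x(t))/\ell(t)$, write $v(t,x)=\ell^{-d/2}f(t,y)$, and set
$$\mathcal M(t)=\operatorname{Im}\int\psi_0(y)\cdot\bar v\,\nabla v\,dx=O(N).$$
We estimate the four contributions to $\dot{\mathcal M}$.

- The linear flow gives $\ell^{-1-\alpha}\langle i[H,\mathcal A]f,f\rangle$.
- The term $F(v)$ gives $-\mu\frac p\sigma\int\operatorname{div}_x(\psi_0(y))|v|^\sigma=O(\ell^{-1}\|v\|_\sigma^\sigma)$.
- The error $G$ gives $O(\int|G|w)$.
- We have $\partial_t\psi_0(y)=-\ell^{-1}\psi_0'(y)z$ with $z=\dot x+\dot\ell y$, and $\psi_0'z\cdot z\le(|\dot x|+|\dot\ell|)^2$. By (2.5) and Cauchy–Schwarz, this contributes $O\big(\ell^{-2}(|\dot x|+|\dot\ell|)\sum_j\|X_jf\|_2\big)$.

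Since $\|X_jf\|_{H^{-1}}\lesssim1$, interpolation gives $\|X_jf\|_2\lesssim\mathcal E(f)^{1/\alpha}$. Lemma 2.4 and Young's inequality now yield
$$c\,\ell^{-1-\alpha}\mathcal E(f)\le\dot{\mathcal M}+\frac C\ell\big(\ell^{-\alpha}+|\dot x|^{\alpha'}+|\dot\ell|^{\alpha'}+\|v\|_\sigma^\sigma\big)+C\int|G|w .$$
Put $\mathcal E_k=\int_{I_k}\ell^{-\alpha}\mathcal E(f)\,dt$. Integrating over $J$ and using (3.5)–(3.7), we get
$$\sum_{k<n}\nu_k\mathcal E_k\lesssim\sum_{k<n}\nu_k+\sqrt m\,N.$$
Choose $n=n(m)$ so large that $N\ge m$ and $\sqrt mN\le\sum_{k<n}\nu_k$. Then $\sum\nu_k\mathcal E_k\le C_1\sum\nu_k$, with $C_1$ independent of $m$.

*Passing to the limit.* Integrating over levels again, we find a component of some set $\{\nu_k\ge\lambda\}$ on which $\mathcal E_k$ has mean at most $C_1$. This component contains an index $k_m$ such that
$$\sum_{i<j}\mathcal E_{k_m+i}\le2C_1j\qquad(1\le j\le m/2).$$
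Otherwise, starting from its left end, we could cover more than half of it by disjoint intervals on which the mean exceeds $2C_1$.

Translate and rescale so that $(t_{k_m},N_{k_m},x_{k_m})$ becomes $(0,1,0)$. Along a subsequence the data converge in $\mathcal C$. By stability, the solutions and their block times converge too. The rescaled frequency cutoff is at least $m$, so $v$ has the same limit.

On any fixed number of blocks, $\ell\to\infty$ and $x(t)$ stays bounded. Hence $\langle y\rangle^{-3/2}\nabla v$ converges in distributions to the gradient of the limit. Since
$$\ell^{-\alpha}\mathcal E(f)\ge\|\langle y\rangle^{-3/2}\nabla v\|^2_{\dot H^{\alpha/2-1}_x},$$
weak lower semicontinuity gives (3.4).

**Step 4.** From now on $u$ is the solution in (3.4), with its own parameters $t_k,N_k,x(t)$. By Lemma 2.2, $\|u(t)\|_{\dot H^{\alpha/2}}\sim1$. Compactness of $\mathcal C$ then gives $N_k\lesssim1$, so $|\dot x|\lesssim1$. Together with (3.4) we get $t_j\sim j$. The vector $a=\mathcal P(u)/M(u)$ is constant.

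Let $T=t_j\to\infty$. Every $o(1)$ below is uniform for $0\le t\le T$. Take a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. For an orthogonal projection $\Pi$ of $\mathbb R^d$ put
$$\theta=\chi\Big(\frac{\log\langle x-x(t)\rangle}{\log T}\Big),\qquad\psi=\theta^2\,\Pi(x-x(t)),$$
$$\mathcal V(t)=\operatorname{Re}\int\psi\cdot\bar u\,(D-a)u\,dx=O(T^{3/4}).$$
Lemma 2.2 justifies differentiating $\mathcal V$, by first applying $P_{\le N}$ and then letting $N\to\infty$.

The functions $\nabla\theta$ and $\psi'-\theta^2\Pi$ tend to zero uniformly, together with all their spatial derivatives. For $k<j$ we have $N_k^{-1}\lesssim T^{1/\alpha}=o(T^{1/2})$. So the mass outside $\{\theta=1\}$ is $o(1)$. By interpolation, $g=\theta u$ satisfies $g-u=o(1)$ in $H^1\cap L^\sigma$.

The motion of the centre contributes $-\Pi\dot x\cdot(\mathcal P-aM)+o(1)=o(1)$ to $\dot{\mathcal V}$. The nonlinearity contributes $-\mu\frac p\sigma\operatorname{tr}\Pi\,\|g\|_\sigma^\sigma+o(1)$. The linear flow contributes
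$$\operatorname{Re}\sum_l\langle i[H,\psi_l]u,(D_l-a_l)u\rangle.$$
By (2.4), replacing $H$ by $h_\epsilon(D)$ costs $O(\epsilon^{\alpha-1})$. For fixed $\epsilon$, the first order commutator expansion gives
$$i[h_\epsilon(D),\psi_l]=\nabla h_\epsilon(D)\cdot\nabla\psi_l+o(1)\quad\text{as operators }H^{\alpha/2}\to H^{1-\alpha/2},$$
because the remainder involves only derivatives of $\psi$ of order at least two. With further errors $o(1)$, we replace $\psi'$ by $\theta^2\Pi$ and commute one factor $\theta$ to the other side. Letting $T\to\infty$ and then $\epsilon\to0$, we obtain
$$\frac1\alpha\dot{\mathcal V}=\int|\xi|^{\alpha-2}\,\Pi\xi\cdot(\xi-a)|\hat g|^2-\mu\frac{\operatorname{tr}\Pi}d\cdot\frac2\sigma\|g\|_\sigma^\sigma+o(1).\tag{3.8}$$

For $\Pi=I$ the first term is $\mathcal G(g)+o(1)$. Note also that $M(g)\le M(u)$. We distinguish the following cases.

- If $\mu=-1$, use $\Pi=I$ and $\mathcal G\ge0$.
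- In the radial focusing case, $a=0$ and $g$ is radial. Use $\Pi=I$ and the radial form of (1.3).
- If $M(u)<\varrho M_Q$ with $\varrho$ from (a), (b) or (c), use $\Pi=I$ and Proposition 2.5.
- If $\varrho$ comes from (d), rotate so that $a$ is parallel to $\mathbf e_1$, and take $\Pi\xi=(0,\xi')$. The first term is then $\mathcal G_\perp(g)$, and Proposition 2.5 applies again.

In every case (3.8) gives $\dot{\mathcal V}\ge c\|u\|_\sigma^\sigma-o(1)$ with $c>0$. Integrating over $[0,T]$ yields $cj-o(T)\lesssim T^{3/4}$. This contradicts $T\sim j$. ∎

*Proof of Theorem 1.1.* Theorem 1.2 excludes blow-up for $\mu=-1$. For $\mu=1$, combine it with Lemma 3.2. ∎

## 4. Appendix

The arguments here follow [16, 17, 19] for $\alpha=2$ and [18] for $\alpha=4$. For radial functions all translation parameters can be taken to be zero, since rescaled translates escaping to infinity have zero weak limit when $d\ge2$.

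*Linear profiles.* For $m\ge2+4/d$, Lemma 2.1 gives
$$\|e^{-itH}f_N\|_{L^m_{t,x}}\lesssim N^{d/2-(d+\alpha)/m}\|f_N\|_2.$$
The exponent $\sigma$ lies strictly inside this range, so real interpolation gives $\|e^{-itH}f\|_{L^\sigma_{t,x}}^\sigma\lesssim\sum_N\|f_N\|_2^\sigma$.

Suppose that $\|f\|_2\lesssim1$ and $\|e^{-itH}f\|_{L^\sigma_{t,x}}\ge\epsilon$. Discarding the dyadic pieces of small $L^2$ norm leaves boundedly many, and one of these has $\|e^{-itH}f_N\|_{L^\sigma_{t,x}}\gtrsim_\epsilon1$. Hölder's inequality between $L^{2+4/d}$ and $L^\infty$ gives a point at which $|e^{-itH}f_N(x)|\gtrsim_\epsilon N^{d/2}$.

Extracting weak limits repeatedly, we can therefore write a subsequence of any bounded sequence $u_n(0)$ as
$$u_n(0)=\sum_{j\le l}T_n^j\phi^j+w_n^l,\qquad T_n^j=g_n^je^{-is_n^jH},\quad g_n^j=g_{N_n^j,x_n^j},$$
with the following properties:

- either $s_n^j\equiv0$ or $s_n^j\to\pm\infty$;
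- $(T_n^j)^{-1}T_n^k\rightharpoonup0$ for $j\ne k$, and $(T_n^j)^{-1}w_n^l\rightharpoonup0$ for $j\le l$;
- $M(u_n)=\sum_{j\le l}M(\phi^j)+M(w_n^l)+o(1)$;
- $\lim_l\limsup_n\|e^{-itH}w_n^l\|_{L^\sigma_{t,x}}=0$.

*Nonlinear profiles.* Let $v^j$ be the solution with $v^j(s_n^j)-e^{-is_n^jH}\phi^j\to0$ in $L^2$. Put $v_n^j(t)=g_n^jv^j((N_n^j)^\alpha t+s_n^j)$. Suppose that the intervals $J_n\ni0$ satisfy $\limsup_nS_{J_n}(v_n^j)<\infty$ for each $j$, with the convention that $S=\infty$ beyond the lifespan. Then
$$\limsup_nS_{J_n}(u_n)<\infty,\qquad\lim_l\limsup_n\Big\|u_n-\sum_{j\le l}v_n^j-e^{-itH}w_n^l\Big\|_{L^\infty(J_n;L^2)}=0.\tag{4.1}$$

Indeed, distinct profiles separate in scale or in space-time position. Approximation by compactly supported functions shows that $v_n^jv_n^k\to0$ in $L^{\sigma/2}_{t,x}$ for $j\ne k$. Hence $F(\sum_{j\le l}v_n^j)-\sum_{j\le l}F(v_n^j)\to0$ in $L^{\sigma'}_{t,x}$. Also $S(v^j)\lesssim M(\phi^j)^{\sigma/2}$ for all but finitely many $j$, so $\limsup_nS_{J_n}(\sum_{j\le l}v_n^j)$ is bounded independently of $l$. Stability now gives (4.1).

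*Proof of Lemma 3.1.* Consider solutions with $\limsup M(u_n)\le M_c$ whose norms $S$ tend to infinity on both sides of $t=0$. Such sequences exist by the definition of $M_c$. By (4.1) some profile has mass $M_c$. It is then the only one, and $w_n^1\to0$ in $L^2$. If $s_n^1\to\pm\infty$, the free evolution of $u_n(0)$ is small on a half-line, which is impossible. Thus $(g_n^1)^{-1}u_n(0)$ converges. By stability, the solution with the limiting datum has $S=\infty$ on both sides.

So the set $\mathcal K$ of data of mass $M_c$ with $S=\infty$ on both sides is nonempty, invariant under the flow, and sequentially compact modulo the maps $g_{N,x}$. Let $\mathcal C$ consist of those $f\in\mathcal K$ for which $\{|\xi|\le1\}$ and each half-space $\{x_i>0\}$ carry half of the mass. These closed conditions keep the parameters from escaping, so $\mathcal C$ is compact. Every element of $\mathcal K$ lies in some $g_{N,x}\mathcal C$.

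Define $t_k$, $k\in\mathbb Z$, by $t_0=0$ and $S_{I_k}(u)=1$. By stability, $t_1$, the orbit on $I_0$, and $\mathbf 1_{I_0}F(u)\in L^{\sigma'}_{t,x}$ depend continuously on $u(0)\in\mathcal C$. Compactness, scaling and Lemma 2.1 give the stated properties of the blocks. The bounds on $N_{k+1}/N_k$ and $N_k|x_{k+1}-x_k|$ hold because $g_{N,x}$ tends weakly to zero when its parameters escape.

Finally, let $k_n$ maximize $N_k$ over $|k|\le n$. Replacing $u$ by $\bar u(-t)$ if necessary, we may assume $k_n\le0$. Rescale at $t_{k_n}$ and pass to a limit in $\mathcal C$, with convergent parameters. The limit has $N_k\le1$ for all $k\ge0$. ∎

*Proof of Lemma 3.2.* Suppose that the lemma fails. After translating time and rescaling, there are solutions $u_n$ of mass at most $m$ which blow up at time $1$ and satisfy
$$\sup_x\int_{B(x,n(1-t)^{1/\alpha})}|u_n(t)|^2\le M_c-\eta\qquad(0\le t<1).\tag{4.2}$$
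Decompose $u_n(0)$. Along a subsequence, each $S_{[0,1]}(v_n^j)$ either is bounded or tends to infinity. Call $j$ *bad* in the second case. A bad index exists by (4.1). Bad profiles have mass at least $M_c$, so there are finitely many, and none has $s_n^j\to+\infty$.

Let $\tau_n<1$ be the first time at which $\max_{j\text{ bad}}S_{[0,\tau_n]}(v_n^j)=1$. We may assume that the maximum is attained at $j=1$. Then $(N_n^1)^\alpha\tau_n+s_n^1$ converges to a point $s_*$ in the lifespan of $v^1$. Since $j=1$ is bad,
$$(N_n^1)^\alpha(1-\tau_n)\ge c>0.$$

Apply (4.1) on $[0,\tau_n]$. For each $j$ we can write $v_n^j(\tau_n)=e^{-i\tau_nH}T_n^j\phi_n^j$, with $\phi_n^j$ in a precompact subset of $L^2$. This is because $e^{isH}v^j(s)$ has precompact range on any interval where $S(v^j)$ is finite. The weak orthogonality relations therefore give
$$(g_n^1)^{-1}u_n(\tau_n)\rightharpoonup v^1(s_*).$$
Since $M(v^1)\ge M_c$, there is $R$ such that
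$$\liminf_n\int_{B(x_n^1,R/N_n^1)}|u_n(\tau_n)|^2>M_c-\eta.$$
But $R/N_n^1\le Rc^{-1/\alpha}(1-\tau_n)^{1/\alpha}$. This contradicts (4.2) for large $n$. ∎

## References

1. V. Banica, *Remarks on the blow-up for the Schrödinger equation with critical mass on a plane domain*, Ann. Sc. Norm. Super. Pisa 3 (2004).
2. P. Bégout, A. Vargas, *Mass concentration phenomena for the $L^2$-critical nonlinear Schrödinger equation*, Trans. Amer. Math. Soc. 359 (2007).
3. J. Bellazzini, R. Frank, N. Visciglia, *Maximizers for Gagliardo–Nirenberg inequalities and related non-local problems*, Math. Ann. 360 (2014).
4. T. Boulenger, E. Lenzmann, *Blowup for biharmonic NLS*, Ann. Sci. Éc. Norm. Supér. 50 (2017).
5. J. Bourgain, *Refinements of Strichartz' inequality and applications to 2D-NLS with critical nonlinearity*, Int. Math. Res. Not. (1998).
6. M. Chae, S. Hong, S. Lee, *Mass concentration for the $L^2$-critical nonlinear Schrödinger equations of higher orders*, arXiv:0904.3021.
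7. M. Del Pino, J. Dolbeault, *Best constants for Gagliardo–Nirenberg inequalities and applications to nonlinear diffusions*, J. Math. Pures Appl. 81 (2002).
8. L. Dinh, *Finite-time blow-up of radial negative-energy solutions for the mass-critical biharmonic nonlinear Schrödinger equation*, arXiv:2612.08503.
9. V. D. Dinh, *On the focusing mass-critical nonlinear fourth-order Schrödinger equation below the energy space*, arXiv:1706.09304.
10. B. Dodson, *Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schrödinger equation when $d\ge3$*, J. Amer. Math. Soc. 25 (2012).
11. B. Dodson, *Global well-posedness and scattering for the mass critical nonlinear Schrödinger equation with mass below the mass of the ground state*, Adv. Math. 285 (2015).
12. G. Fibich, B. Ilan, G. Papanicolaou, *Self-focusing with fourth-order dispersion*, SIAM J. Appl. Math. 62 (2002).
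13. L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
14. V. Karpman, A. Shagalov, *Stability of solitons described by nonlinear Schrödinger-type equations with higher-order dispersion*, Phys. D 144 (2000).
15. M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).
16. S. Keraani, *On the blow up phenomenon of the critical nonlinear Schrödinger equation*, J. Funct. Anal. 235 (2006).
17. R. Killip, T. Tao, M. Visan, *The cubic nonlinear Schrödinger equation in two dimensions with radial data*, J. Eur. Math. Soc. 11 (2009).
18. B. Pausader, S. Shao, *The mass-critical fourth-order Schrödinger equation in high dimensions*, J. Hyperbolic Differ. Equ. 7 (2010); arXiv:0906.1547.
19. T. Tao, M. Visan, X. Zhang, *Minimal-mass blowup solutions of the mass-critical NLS*, Forum Math. 20 (2008).
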